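\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Mc}{\mathcal{M}^{c}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\CH}{\mathrm{CH}}

\title{Complete families of curves of compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest dimension of a complete subvariety of the moduli space of complex curves of compact type is $\lfloor 3g/2\rfloor-2$, in every genus $g\geq 2$. Tautological relations of the kind found by Morita and Randal-Williams reduce the problem to genus three, where it is a theorem of Keel and Sadun.
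\end{abstract}
\maketitle

\section{Introduction}

A stable curve is of \emph{compact type} if its dual graph is a tree, or equivalently if its Jacobian is an abelian variety. Such curves form an open substack
$$\Mc_{g,n}\subset\Mb_{g,n}$$
of the moduli stack of stable $n$-pointed curves of genus $g$. We work over $\bC$, take Chow groups with rational coefficients, and always suppose that $2g-2+n>0$. Subvarieties are closed and irreducible.

For $g\geq1$ the space $\Mc_{g,n}$ is not complete, and a problem going back to Diaz \cite{Diaz2} asks how large a complete subvariety of it can be. Our main theorem gives the answer.

\begin{MainThm}\label{thm:Main}
For $g\geq 1$, the largest dimension of a complete subvariety of $\Mc_{g,n}$ is
$$\left\lfloor \frac{3g}{2}\right\rfloor-2+n.$$
\end{MainThm}

This was proved for $g\leq 23$ by Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}. For larger $g$ the best established upper bound on $\Mc_g$ was $2g-4$. The value in the theorem was first put forward by Krichever \cite{Krichever}; we discuss these works in \S\ref{sec:Earlier}.

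The \emph{geometric genus} of a stable curve is the sum of the genera of the components of its normalisation. It equals $g$ precisely for curves of compact type, and Theorem \ref{thm:Main} extends to every other value.

\begin{MainThm}\label{thm:Geometric}
Let $1\leq\gamma\leq g$. The least codimension of a subvariety of $\Mb_{g,n}$ containing only curves of geometric genus at least $\gamma$ is $\lceil 3\gamma/2\rceil-1$.
\end{MainThm}

\begin{rem}
Both theorems fail in characteristic $p$. There the curves of $p$-rank zero form a complete locus of dimension $2g-3$ in $\Mc_g$ \cite{FvdG}. The proof below traces this difference to a single fact about abelian threefolds.
\end{rem}

\subsection{Relation to theorems of Diaz and of Keel and Sadun}

Diaz \cite{Diaz1,Diaz2} bounded the dimension of complete subvarieties by $g-2$ in $\cM_g$ and by $2g-3$ in $\Mc_g$. Looijenga \cite{Looijenga} explained the first bound by a tautological vanishing theorem. The class $\kappa_1$ is ample on $\Mb_g$ \cite{Cornalba}, so $\kappa_1^d$ has positive degree on any complete subvariety of dimension $d$, whereas $\kappa_1^{g-1}=0$ on $\cM_g$. Graber and Vakil \cite{GV} gave the same kind of explanation for the second bound.

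Vanishing alone cannot do better, because $\kappa_1^{2g-3}\neq0$ on $\Mc_g$. Keel and Sadun improved the bound to $2g-4$ for $g\geq3$ by a curvature argument on the moduli space $\cA_g$ of principally polarised abelian varieties. We need only the first case of their theorem.

\begin{thm}[Keel--Sadun \cite{KS}]\label{thm:KS}
Over $\bC$, the space $\cA_3$ has no complete subvariety of dimension $3$.
\end{thm}

Thus in genus three there is a non-zero tautological class which no complete subvariety detects. We shall show that in higher genus there are enough relations to express $\kappa_1^d$ in terms of such classes as soon as $d>3g/2-2$.

\subsection{Constructing complete families}\label{sec:Construction}

The existence part of both theorems comes from the following construction, which for $\gamma=g$ is the known one; see \cite{GMST}.

Consider the Torelli map from $\Mb_{g,n}$ to the Satake compactification of $\cA_g$, which sends a curve to the Jacobian of its normalisation. For $\gamma=1$ or $2$, the curves of geometric genus less than $\gamma$ are sent into a closed set of dimension $\gamma-1$, while the whole image has dimension at least $\gamma$. A component of the preimage of $\gamma$ general hyperplanes therefore avoids these curves. It has codimension $\gamma=\lceil3\gamma/2\rceil-1$.

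For $\gamma\geq3$, take such a subvariety of $\Mb_{g-2,n+1}$ for the value $\gamma-2$, and one of $\Mb_{2,1}$ for the value $2$, and glue them. The result contains only curves of geometric genus at least $\gamma$, and its codimension in $\Mb_{g,n}$ is
$$\bigl(\lceil 3(\gamma-2)/2\rceil-1\bigr)+2+1=\lceil3\gamma/2\rceil-1.$$
For $\gamma=g$ it is a complete subvariety of $\Mc_{g,n}$ of dimension $\lfloor3g/2\rfloor-2+n$.

\subsection{The class $\Omega$ in compact type}

To a line bundle of fibre degree zero on a family of smooth curves, with first Chern class $c$, one may attach the class $\Omega=-\pi_*(c^2)$ on the base. Extending work of Morita \cite{Morita}, Randal-Williams \cite{RW} showed that $\Omega^{g+1}$ vanishes in rational cohomology. He applied this to all linear combinations $c=\sum A_ix_i$ of marked points, and regarded the result as a polynomial identity in the weights $A_i$, whose coefficients may be pushed forward. This is the source of our relations.

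For $A\in\bZ^n$ with $\sum A_i=0$, the Abel--Jacobi map given by $\sum A_ix_i$ extends over $\Mc_{g,n}$. Let $\theta$ be the symmetric theta class on the universal abelian variety, trivialised along the zero section. By Hain's formula \cite{Hain,GZ}, the pullback of $2\theta$ is
\begin{equation}\label{eq:Hain}
\Omega_A=\sum_{i=1}^nA_i^2\psi_i-\sum_{\delta}A_\delta^2\,\delta\in\CH^1(\Mc_{g,n}).
\end{equation}
Here $\psi_i$ is the cotangent class at the $i$-th point, $\delta$ runs over the boundary divisors, and $A_\delta$ is the sum of the weights on either side of the node. As $\theta^{g+1}=0$ also holds in the Chow ring \cite{DM}, we have
\begin{equation}\label{eq:Omega}
\Omega_A^{g+1}=0\in\CH^{g+1}(\Mc_{g,n})\qquad\text{for all such }A.
\end{equation}

\subsection{Trees and null classes}

We write $\pi\colon\Mc_{g,n+1}\to\Mc_{g,n}$ for the forgetful map, which is proper, and put $\kappa_j=\pi_*(\psi_{n+1}^{j+1})$. In particular $\kappa_0=2g-2+n$.

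\begin{defn}
A \emph{decorated tree} $T$ is the dual graph of a stable pointed curve of compact type, together with a monomial in the $\kappa$- and $\psi$-classes at each vertex $v$. We write $h(v)$ for the genus of $v$ and $e(v)$ for the degree of its monomial. The class $[T]$ is the pushforward of the product of these monomials along the gluing map. Its degree, $\deg T$, is the number of edges plus $\sum_v e(v)$. We call $T$ \emph{reduced} if $e(v)\leq\max(h(v)-1,0)$ for every $v$.
\end{defn}

We use the usual rules for multiplying these classes and for moving them along $\pi$; see \cite{AC} and \cite[Appendix A]{GP}. Cutting an edge of $T$ gives two decorated trees, each with one new leg, which we call \emph{branches} of $T$. The \emph{branches at} a vertex $v$ are those which are cut off by an edge at $v$ and do not contain $v$. A vertex of genus zero is called \emph{rational}. By a \emph{leaf} we mean a branch consisting of one undecorated vertex of genus one, and by a \emph{cherry} a branch consisting of a trivalent rational vertex carrying two leaves.

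\begin{defn}
A class in $\CH^k(\Mc_{g,n})$ is \emph{null} if it has degree zero on every complete subvariety of dimension $k$. We write $\alpha\sim\beta$ if $\alpha-\beta$ is null.
\end{defn}

\begin{lem}\label{lem:Null}
Let $\alpha$ be null. Then
\begin{enumerate}[(i)]
\item $\pi^*\alpha$ is null;
\item $\xi_*(\alpha\times\beta)$ is null, for every gluing map $\xi\colon\Mc_{g_1,n_1+1}\times\Mc_{g_2,n_2+1}\to\Mc_{g,n}$ and every homogeneous Chow class $\beta$ on the second factor.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X$ be a complete subvariety of the relevant dimension. The degree of $\pi^*\alpha$ on $X$ is that of $\alpha$ on $\pi_*[X]$, which gives (i). For (ii), the refined pullback $\xi^![X]$ is a cycle class on $\xi^{-1}(X)$, which is complete because $\xi$ is finite. Capping with $\beta$ and projecting to the first factor gives a linear combination of complete subvarieties. The degree of $\xi_*(\alpha\times\beta)$ on $X$ is the degree of $\alpha$ on this combination.
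\end{proof}

\subsection{Calculations}

The following examples show the mechanism of the proof. They use the fact that $\Mc_{3,1}$ has no complete subvariety of dimension $4$, which follows from Theorem \ref{thm:KS}.

\begin{example}
In genus $4$, the only reduced tree of degree $5$ without legs is the tree $H$ obtained by joining two cherries. Cutting off a leaf gives a class of degree $4$ on $\Mc_{3,1}$, so $[H]$ is null.
\end{example}

\begin{example}
In genus $5$ and degree $6$ there are two reduced trees which cannot be dismissed by looking at one branch. The tree $T_1$ has a rational vertex carrying three leaves and a cherry. The tree $T_2$ has a vertex of genus one carrying two cherries. Gluing a leaf to the null class $\pi^*[H]$ gives $2[T_1]\sim0$, and the relation $\Omega_A^2=0$ on $\Mc_{1,4}$ then gives $3[T_2]\sim0$.
\end{example}

\subsection{Relation to the work of Krichever and of Grushevsky, Mondello, Salvati Manni and Tsimerman}\label{sec:Earlier}

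In a preprint of 2012, Krichever \cite{Krichever} announced the upper bound $3g/2-2$, by way of real-normalised differentials. We know of no published or completed version of that argument, and we make no use of it.

Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} later used the Ax--Schanuel theorem to find the largest dimension of a complete subvariety of $\cA_g$, and deduced Theorem \ref{thm:Main} for $g\leq23$. That dimension grows quadratically in $g$, so it gives no information about $\Mc_g$ in high genus. The proof here is independent of theirs. It does not classify the subvarieties of maximal dimension.

\section{Proof of Theorem \ref{thm:Main}}

By \S\ref{sec:Construction} only the upper bound remains. We first draw two consequences from \eqref{eq:Omega}, and then argue by induction on the genus.

\subsection{Two consequences of the relation}

The first is a known theorem. It is due to Looijenga \cite{Looijenga} and Ionel \cite{Ionel} on the locus of smooth curves, and to Faber and Pandharipande \cite{FP} with tautological boundary terms. That it follows from the vanishing of $\theta^{g+1}$ was shown by Clader, Grushevsky, Janda and Zakharov \cite{CGJZ}. We include a short derivation along those lines.

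\begin{prop}\label{prop:Reduced}
The class of any decorated tree is a linear combination of classes of reduced trees.
\end{prop}
\begin{proof}
Write $\alpha\equiv\beta$ if $\alpha-\beta$ is a combination of classes of decorated trees having at least one edge. The number of edges of a stable tree of given type is bounded. So it is enough to show that every monomial in the $\kappa$- and $\psi$-classes on $\Mc_{g,n}$ of degree at least $\max(g,1)$ is $\equiv0$. For $g=0$ this is standard, so let $g\geq1$.

The relation $\equiv$ is preserved by $\pi^*$ and by multiplication with $\kappa$- and $\psi$-classes. Moreover
\begin{equation}\label{eq:Descend}
\alpha\equiv0\quad\Longrightarrow\quad\pi_*(\psi_{n+1}\alpha)\equiv0,
\end{equation}
since forgetting a leg removes an edge only if the leg lies on a trivalent rational vertex, where its $\psi$-class vanishes. Now use $\kappa_j\beta=\pi_*(\psi_{n+1}\cdot\psi_{n+1}^j\pi^*\beta)$ and induct on the number of $\kappa$-factors. This reduces us to monomials $\psi^e=\prod\psi_i^{e_i}$ of degree exactly $g$.

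Apply \eqref{eq:Omega} on $\Mc_{g,n+1}$ with weights $A_1,\ldots,A_n$ and $B=-\sum A_i$. Put $P=\sum_{i\leq n}A_i^2\psi_i$ on $\Mc_{g,n}$, and let $E_i$ be the image of the $i$-th section of $\pi$. Up to boundary divisors other than the $E_i$, formula \eqref{eq:Hain} reads
$$\pi^*P+B^2\psi_{n+1}-\sum_i(2A_iB+B^2)E_i.$$
Terms of $\Omega^{g+1}$ involving one of the other divisors have pushforward $\equiv0$. We have $\psi_{n+1}E_i=0$, $E_i^2=-E_i\,\pi^*\psi_i$, and $E_iE_j=0$ for $i\neq j$. Pushing forward therefore gives
\begin{equation}\label{eq:Pushed}
\sum_{j=0}^g\binom{g+1}{j+1}P^{g-j}\Bigl(B^{2j+2}\kappa_j-\sum_{i=1}^n(2A_iB+B^2)^{j+1}\psi_i^j\Bigr)\equiv0.
\end{equation}
We regard this as an identity of polynomials in $A_1,\ldots,A_n$ with coefficients modulo $\equiv$.

The term $j=0$ is $2g(g+1)B^2P^g$, and it cancels against a part of the term $j=1$. What remains is divisible by $B^3$. Dividing by $B^3$ and restricting to $B=0$, we find that $\sum_iA_iF_i$ vanishes on the hyperplane $\sum A_i=0$, where
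$$F_i=3P^{g-1}\psi_i+2(g-1)A_i^2P^{g-2}\psi_i^2$$
and the second summand is absent for $g=1$. Thus
$$\sum_iA_iF_i\equiv(A_1+\cdots+A_n)\,Q$$
for a polynomial $Q$ of degree $2g-2$.

Suppose that $n>4g$, and write $Q=\sum_Sq_S\prod_{i\in S}A_i$, where $S\subset\{1,\ldots,n\}$ and each $q_S$ is a polynomial in the squares $A_i^2$. We claim that $q_S\equiv0$ for $S\neq\emptyset$. If not, let $m\geq1$ be the largest size of a set with $q_S\not\equiv0$. Each monomial on the left has just one odd exponent, so
$$\sum_{S\subset S',\ |S|=m}q_S\equiv0\qquad\text{for every }S'\text{ of size }m+1.$$
As $m\leq 2g-2<n/2$, the inclusion matrix of $m$-element subsets in $(m+1)$-element subsets has rank $\binom nm$. This is a contradiction.

Hence $F_i\equiv q_\emptyset$ is independent of $i$. For $|f|=g-1$, the coefficient of $\prod_k A_k^{2f_k}$ in $F_i$ is
$$\frac{(g-1)!}{\prod_k f_k!}\,(2f_i+3)\,\psi^f\psi_i.$$
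It follows that the classes $\bigl(\prod_i(2e_i+1)!!\bigr)\psi^e$ with $|e|=g$ all agree modulo $\equiv$. By \eqref{eq:Descend} and the formula $\pi_*(\psi_{n+1}\psi^e)=\kappa_0\psi^e$, the same is then true for every $n\geq1$.

For $n=2$ this says that $\psi_1^{g-j}\psi_2^j$ is $\equiv$ a positive multiple of $\psi_1^g$. By \eqref{eq:Descend}, the same holds for $\kappa_j\psi_1^{g-j}$ on $\Mc_{g,1}$. But \eqref{eq:Pushed} with $n=1$ and $A_1=-1$ is
$$\psi_1^g+\sum_{j=0}^g\binom{g+1}{j+1}\kappa_j\psi_1^{g-j}\equiv0,$$
so $\psi_1^g\equiv0$ on $\Mc_{g,1}$. Pulling back gives $\psi_1^g\equiv0$ on each $\Mc_{g,n}$, and so $\psi^e\equiv0$ whenever $|e|=g$.
\end{proof}

The second consequence is a form of Getzler's relation \cite{Getzler}. For $S\subset\{1,\ldots,n\}$ with $|S|\geq2$, let $D_S\subset\Mc_{1,n}$ be the divisor on which exactly the points of $S$ lie on a rational tail. Put
$$\Delta_{ij}=\sum_{S\ni i,j}D_S.$$
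Let $J\subset\CH^2(\Mc_{1,n})$ be spanned by the undecorated trees with two edges which have two adjacent rational vertices.

\begin{prop}\label{prop:GenusOne}
For $n\geq4$ we have $\Delta_{12}\Delta_{34}+\Delta_{13}\Delta_{24}+\Delta_{14}\Delta_{23}\in J$.
\end{prop}
\begin{proof}
Since $\psi_1=0$ on $\Mc_{1,1}$, we have $\psi_i=\sum_{S\ni i}D_S$ on $\Mc_{1,n}$. So \eqref{eq:Hain} becomes $\Omega_A=-2\sum_{i<j}A_iA_j\Delta_{ij}$.

If $S$ and $S'$ meet, then $D_SD_{S'}\in J$. Indeed, the product is zero unless one set contains the other, and for a strict inclusion it is one of the generators of $J$. For $S=S'$ it is the pushforward from $D_S$ of minus the sum of the two $\psi$-classes at the node. The class on the rational side is a sum of boundary divisors. By the formula above, the class on the other side is a sum of divisors on which the node lies on a rational tail. Both give elements of $J$.

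Hence $\Delta_{ij}\Delta_{kl}\in J$ whenever $\{i,j\}$ meets $\{k,l\}$. For $A=(1,1,-1,-1,0,\ldots,0)$, the class $\Omega_A^2=0$ is therefore congruent modulo $J$ to $8$ times the stated sum.
\end{proof}

\subsection{The induction}

Put $b(g,n)=3g/2-2+n$. We show by induction on $g\geq1$ that complete subvarieties of $\Mc_{g,n}$ have dimension at most $b(g,n)$.

The fibres of $\pi$ are curves. As the coarse space of $\Mc_{1,1}$ is affine, this deals with $g=1$. For $g\geq2$ it allows us to take $n=0$.

Given the cases $g\leq2$, the case $g=3$ is Theorem \ref{thm:KS}. Indeed, the boundary of $\Mc_3$ is the image of $\Mc_{1,1}\times\Mc_{2,1}$ under a finite map, so its complete subvarieties have dimension at most $2$. A complete threefold in $\Mc_3$ would therefore meet $\cM_3$, and by Torelli's theorem its image in $\cA_3$ would be a complete threefold.

From now on let $g=2$ or $g\geq4$, assume the bound in all smaller positive genera, and put
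$$d=\lfloor3g/2\rfloor-1.$$
If the bound failed, then by taking hyperplane sections we would find a complete subvariety of $\Mc_g$ of dimension $d$, and $\kappa_1^d$ would not be null. By Proposition \ref{prop:Reduced}, it is thus enough to show that \emph{every reduced tree of genus $g$ and degree $d$ without legs has null class}.

We call a branch \emph{odd} or \emph{even} according to the parity of its genus.

\begin{defn}
A stable tree of odd genus without legs is \emph{critical} if it is undecorated, and each of its vertices either has genus one and no odd branches, or is rational and has exactly three odd branches.
\end{defn}

\begin{prop}\label{prop:Critical}
Let $T$ be a reduced tree of genus $g$ and degree $d$ without legs. If $[T]$ is not null, then $g$ is odd and $T$ is critical.
\end{prop}
\begin{proof}
For a decorated tree $U$ of genus $h$ with $m$ legs, put $\sigma(U)=b(h,m)-\deg U$. Then $\sigma(T)$ is $-1$ if $g$ is even and $-\frac12$ if $g$ is odd.

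By stability, each branch $U$ of $T$ has genus between $1$ and $g-1$. If $\sigma(U)<0$, then $[U]$ is null by the inductive hypothesis, and so is $[T]$ by Lemma \ref{lem:Null}. Hence $\sigma(U)\geq0$ for every branch. Note that $\sigma(U)$ is an integer precisely when $U$ is even.

If $U_1,\ldots,U_m$ are the branches at a vertex $v$, then adding up genera and degrees gives
\begin{equation}\label{eq:Vertex}
\sigma(T)=\frac{3h(v)}{2}-2-e(v)+\sum_{i=1}^m\sigma(U_i).
\end{equation}
There is a vertex of positive genus, and at any such vertex the right hand side is at least $h(v)/2-1\geq-\frac12$. So $g$ is odd. Furthermore, every vertex of positive genus has $h(v)=1$ and $e(v)=0$, and all its branches have $\sigma=0$ and are therefore even.

The two branches $U$ and $U'$ given by an edge satisfy $\sigma(U)+\sigma(U')=\sigma(T)+1=\frac12$. Thus every odd branch has $\sigma=\frac12$ and every even branch has $\sigma=0$. At a rational vertex \eqref{eq:Vertex} says that $\sum\sigma(U_i)=\frac32$, so there are exactly three odd branches.
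\end{proof}

This completes the inductive step when $g$ is even.

\subsection{Critical trees}

Let $g\geq5$ be odd. In a tree of genus $g$ without legs, orient each edge from its odd side to its even side. An edge then points towards $v$ precisely when it cuts off an odd branch at $v$. In a critical tree, the vertices of genus one have no incoming edges and the rational vertices have exactly three. In particular every edge points to a rational vertex. We call a rational vertex with no outgoing edges a \emph{sink}.

If a critical tree has $k$ rational vertices, then it has $3k=k+g-1$ edges. So $k=(g-1)/2\geq2$, and the tree has degree $d$.

\begin{prop}\label{prop:Adjacent}
An undecorated tree of genus $g$ and degree $d$ without legs has null class if it has two adjacent rational vertices.
\end{prop}
\begin{proof}
By Proposition \ref{prop:Critical} we may suppose that the tree $T$ is critical. Let $v$ be the penultimate vertex on a longest directed path through rational vertices. It has $t\geq1$ outgoing edges, and they all end at sinks, say $u_1,\ldots,u_t$. We show by induction on $t$ that any critical tree having a rational vertex with this property has null class.

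Choose an odd branch $U$ at $v$, and let $T'$ be obtained by deleting $U$ together with the edge joining it to $v$. This tree is stable, as $v$ has valence $t+3$ in $T$. Let it have genus $g'$ and $k'$ rational vertices. It has $3k'-1=k'+g'-1$ edges, so
$$\deg T'=3g'/2-1>b(g',0).$$
As $2\leq g'<g$, the class $[T']$ is null. Its pullback $\pi^*[T']$ is the sum over all ways of placing a leg at a vertex of $T'$. Gluing $U$ to this leg and using Lemma \ref{lem:Null}, we obtain
$$\sum_{w}[T_w]\sim0,$$
where $T_w$ is the tree in which $U$ is attached at the vertex $w$ of $T'$. Note that $T_v=T$.

Moving $U$ from $v$ to $w$ reverses the edges on the path from $v$ to $w$, and no others. If this path leaves $v$ along an incoming edge of $T$, then $v$ has only one incoming edge in $T_w$. If it passes through some $u_i$ and continues, then $u_i$ has only one incoming edge in $T_w$. In these cases $T_w$ is not critical, so has null class. Hence
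\begin{equation}\label{eq:Move}
[T]+[T_{u_1}]+\cdots+[T_{u_t}]\sim0.
\end{equation}
Each $T_{u_i}$ is critical, and in it $v$ has $t-1$ outgoing edges, all ending at sinks. This gives the inductive step for $t\geq2$.

If $t=1$, then five odd branches $U_1,\ldots,U_5$ are attached to the pair of vertices $v$, $u_1$. Let $x_{ij}=x_{ji}$ be the class of the tree with $U_i$ and $U_j$ on one of these vertices and the other three branches on the other. All these trees are critical, and \eqref{eq:Move} says that $x_{ij}+x_{kl}\sim0$ whenever $i,j,k,l$ are distinct. Therefore
$$x_{12}\sim-x_{34}\sim x_{15}\sim-x_{23}\sim x_{45}\sim-x_{12}.$$
So $x_{12}$ is null, and we may number the branches so that $[T]=x_{12}$.
\end{proof}

The proof of Theorem \ref{thm:Main} is completed by the following.

\begin{prop}
Every critical tree of genus $g$ has null class.
\end{prop}
\begin{proof}
By Proposition \ref{prop:Adjacent} we may suppose that no two rational vertices of $T$ are adjacent. Then every edge joins a vertex of genus one to a trivalent rational vertex.

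Let $v$ be a vertex of genus one with distinct neighbours $u$ and $u'$. Let $U_1,U_2$ be the branches at $u$ which do not contain $v$, and let $U_3,U_4$ be those at $u'$. Let $U_5,\ldots,U_n$ be the branches at $v$ containing neither $u$ nor $u'$; each of these is attached at a rational vertex of its own. Write $T_{ij|kl}$ for the tree obtained by putting $U_i,U_j$ on $u$ and $U_k,U_l$ on $u'$. It is again critical with no adjacent rational vertices, and $T=T_{12|34}$.

Glue $U_1,\ldots,U_n$ to the legs in the relation of Proposition \ref{prop:GenusOne}. By Proposition \ref{prop:Adjacent}, the elements of $J$ give null classes. This includes the terms $D_SD_{S'}$ in which $S$ and $S'$ meet. A term with $S$ and $S'$ disjoint also gives a tree with adjacent rational vertices if either set contains an index greater than $4$. What is left is
\begin{equation}\label{eq:Three}
[T_{12|34}]+[T_{13|24}]+[T_{14|23}]\sim0.
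\end{equation}
If $U_1$, $U_2$ and $U_3$ are leaves, the three trees are isomorphic. So the class of our tree is null under the following condition:
\begin{itemize}
\item[$(*)$] some vertex $v$ of genus one carries a cherry, and has a neighbour outside this cherry which carries a leaf.
\end{itemize}

Now root $T$ at a vertex of genus one. Let $u$ be a rational vertex as far from the root as possible, and let $v$ be its parent. Any rational vertex at this distance forms a cherry with its two children. If $v$ has a second child, then $(*)$ holds.

Otherwise $v$ is not the root, because $T$ has at least two rational vertices. Let $u'$ be the parent of $v$, and let $v'$ be the other child of $u'$. If $v'$ is a leaf, then $(*)$ holds again. If not, then $v'$ carries a cherry. Apply \eqref{eq:Three} to $v$, $u$ and $u'$, taking $U_3$ to be the branch containing $v'$. As $U_1$ and $U_2$ are leaves, it gives
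$$[T]+2[T_{13|24}]\sim0.$$
In $T_{13|24}$ the vertex $v'$ still carries its cherry, and its neighbour $u$ carries the leaf $U_1$. So $(*)$ holds for this tree, and $[T]$ is null.
\end{proof}

\section{Proof of Theorem \ref{thm:Geometric}}

Subvarieties of the stated codimension were constructed in \S\ref{sec:Construction}. For the lower bound we fix $\gamma$ and use induction on $g\geq\gamma$. Let $X\subset\Mb_{g,n}$ contain only curves of geometric genus at least $\gamma$.

If $X$ lies in $\Mc_{g,n}$, as it must when $g=\gamma$, then by Theorem \ref{thm:Main} its codimension is at least
$$(3g-3+n)-\bigl(\lfloor3g/2\rfloor-2+n\bigr)=\lceil3g/2\rceil-1\geq\lceil3\gamma/2\rceil-1.$$
Otherwise $g>\gamma$, and $X$ meets the image of the gluing map $\Mb_{g-1,n+2}\to\Mb_{g,n}$. Let $Y$ be a component of its preimage. Both stacks are smooth, so the codimension of $Y$ is at most that of $X$. Gluing two marked points does not change the geometric genus, so by induction the codimension of $Y$ is at least $\lceil3\gamma/2\rceil-1$. \qed

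\begin{thebibliography}{99}

\bibitem{AC}
E.~Arbarello and M.~Cornalba.
\newblock Combinatorial and algebro-geometric cohomology classes on the moduli spaces of curves.
\newblock {\em J. Algebraic Geom.}, 5:705--749, 1996.

\bibitem{CGJZ}
E.~Clader, S.~Grushevsky, F.~Janda, and D.~Zakharov.
\newblock Powers of the theta divisor and relations in the tautological ring.
\newblock {\em Int. Math. Res. Not.}, 2018. arXiv:1605.05425.

\bibitem{Cornalba}
M.~Cornalba.
\newblock On the projectivity of the moduli spaces of curves.
\newblock {\em J. Reine Angew. Math.}, 443:11--20, 1993.

\bibitem{DM}
C.~Deninger and J.~Murre.
\newblock Motivic decomposition of abelian schemes and the Fourier transform.
\newblock {\em J. Reine Angew. Math.}, 422:201--219, 1991.

\bibitem{Diaz1}
S.~Diaz.
\newblock A bound on the dimensions of complete subvarieties of $\mathcal{M}_g$.
\newblock {\em Duke Math. J.}, 51:405--408, 1984.

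\bibitem{Diaz2}
S.~Diaz.
\newblock Complete subvarieties of the moduli space of smooth curves.
\newblock In {\em Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46. Amer. Math. Soc., 1987.

\bibitem{FvdG}
C.~Faber and G.~van~der Geer.
\newblock Complete subvarieties of moduli spaces and the Prym map.
\newblock {\em J. Reine Angew. Math.}, 573:117--137, 2004.

\bibitem{FP}
C.~Faber and R.~Pandharipande.
\newblock Relative maps and tautological classes.
\newblock {\em J. Eur. Math. Soc.}, 7:13--49, 2005.

\bibitem{Getzler}
E.~Getzler.
\newblock Intersection theory on $\overline{\mathcal{M}}_{1,4}$ and elliptic Gromov--Witten invariants.
\newblock {\em J. Amer. Math. Soc.}, 10:973--998, 1997.

\bibitem{GP}
T.~Graber and R.~Pandharipande.
\newblock Constructions of nontautological classes on moduli spaces of curves.
\newblock {\em Michigan Math. J.}, 51:93--109, 2003.

\bibitem{GV}
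T.~Graber and R.~Vakil.
\newblock Relative virtual localization and vanishing of tautological classes on moduli spaces of curves.
\newblock {\em Duke Math. J.}, 130:1--37, 2005.

\bibitem{GMST}
S.~Grushevsky, G.~Mondello, R.~Salvati~Manni, and J.~Tsimerman.
\newblock Compact subvarieties of the moduli space of complex abelian varieties.
\newblock arXiv:2404.06009, 2024.

\bibitem{GZ}
S.~Grushevsky and D.~Zakharov.
\newblock The double ramification cycle and the theta divisor.
\newblock {\em Proc. Amer. Math. Soc.}, 142:4053--4064, 2014.

\bibitem{Hain}
R.~Hain.
\newblock Normal functions and the geometry of moduli spaces of curves.
\newblock In {\em Handbook of moduli, Vol.~I}. Int. Press, 2013.

\bibitem{Ionel}
E.-N. Ionel.
\newblock Topological recursive relations in $H^{2g}(\mathcal{M}_{g,n})$.
\newblock {\em Invent. Math.}, 148:627--658, 2002.

\bibitem{KS}
S.~Keel and L.~Sadun.
\newblock Oort's conjecture for $A_g\otimes\mathbb{C}$.
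\newblock {\em J. Amer. Math. Soc.}, 16:887--900, 2003.

\bibitem{Krichever}
I.~Krichever.
\newblock Real normalized differentials and compact cycles in the moduli space of curves.
\newblock arXiv preprint, 2012.

\bibitem{Looijenga}
E.~Looijenga.
\newblock On the tautological ring of $\mathcal{M}_g$.
\newblock {\em Invent. Math.}, 121:411--419, 1995.

\bibitem{Morita}
S.~Morita.
\newblock Families of Jacobian manifolds and characteristic classes of surface bundles.~I.
\newblock {\em Ann. Inst. Fourier}, 39:777--810, 1989.

\bibitem{RW}
O.~Randal-Williams.
\newblock Relations among tautological classes revisited.
\newblock {\em Adv. Math.}, 231:1773--1785, 2012.

\end{thebibliography}

\end{document}
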